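\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\title[Semipositivity and K\"ahler hyperbolicity]{Semipositivity and K\"ahler hyperbolicity for families of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\bD}{\mathbb D}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{thm}

\begin{document}

\begin{abstract}
We prove a sharp linear isoperimetric inequality for the Weil--Petersson
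form of a family of Calabi--Yau manifolds. It follows that this form has a
primitive on the universal cover of the base which is bounded in terms of the
Teichm\"uller norm. In particular, a projective manifold with a finite map to
a moduli stack of Calabi--Yau manifolds is K\"ahler hyperbolic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f:X\longrightarrow Y$ be a smooth projective morphism whose fibers are
connected and have trivial canonical bundle. Then $f_*\omega_{X/Y}$ is a line
bundle, and the curvature of its Hodge metric is the Weil--Petersson form
$\WP$. Griffiths's inequality $\WP\geq 0$ (see \cite{grif}) is the simplest
case of the Fujita--Kawamata semipositivity theorem (\cite{fujita},
\cite{kawamata}), which Fujino and Fujisawa extended to simple normal crossing
pairs in \cite{ff}. Semipositivity bounds the integral of $\WP$ from below, and
only over holomorphic curves. Here we bound its integral over an arbitrary
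smooth disc, from both sides, by the length of the boundary. Length is measured
by the Teichm\"uller seminorm $\|v\|_T$, which is the maximum over the fiber of
the trace norm of the Kodaira--Spencer form of $v$. Definitions \ref{def-family}
and \ref{def-norm} make this precise.

Our main result is the following (compare \cite[Theorem 7.1 and Corollary
7.3]{mcmullen} for families of curves).

\begin{thm}[Bounded primitive theorem (cf.~Theorem \ref{main})]\label{11}
Let $f:X\longrightarrow Y$ be a K\"ahler family of Calabi--Yau manifolds over a
connected complex manifold, and let $\pi:\widetilde Y\longrightarrow Y$ be the
universal cover.
\begin{enumerate}
\item For every smooth map $u:\bD\longrightarrow Y$ from the closed disc,
\[
\Bigl|\int_{\bD}u^*\WP\Bigr|\leq \int_{\partial u}\|\cdot\|_T .
\]
\item Let $|\cdot|$ be any Riemannian norm on $\widetilde Y$, however small.
Then there is a smooth real $1$-form $\theta$ on $\widetilde Y$ with
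$d\theta=\pi^*\WP$ and $|\theta(v)|\leq \|d\pi(v)\|_T+|v|$ for all $v$.
\end{enumerate}
\end{thm}

The base need not be compact, so it may be a Teichm\"uller space. The constant
in (1) is optimal in every fiber dimension (Example \ref{ex-sharp}). For a
compact base the conclusion is expressed by the following notion.

\begin{defn}[{Hyperbolic classes (cf.~\cite{gromov}, \cite{bk}, \cite{bdet})}]
A class in $H^2(B,\mathbb R)$, where $B$ is a closed manifold, is
\emph{hyperbolic} if the pull-back of a representing form to the universal
cover has a primitive which is bounded for a metric lifted from $B$. This does
not depend on the form or on the metric. A compact K\"ahler manifold is
\emph{K\"ahler hyperbolic} (resp.~\emph{weakly K\"ahler hyperbolic}) if it has
a hyperbolic class which is K\"ahler (resp.~nef and big).
\end{defn}

McMullen \cite{mcmullen} constructed a bounded primitive of the Weil--Petersson
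form for curves by means of quasifuchsian groups. For abelian varieties, K3
surfaces and hyperk\"ahler manifolds, one obtains a bounded primitive from the
period domain, which is a bounded symmetric domain. Neither method is available
for a general Calabi--Yau manifold; see \ref{why} below.

We deduce Theorem \ref{11} from a statement of symplectic topology, Theorem
\ref{iso}, in which no holomorphic structure appears. Its qualitative form is
as follows.

\begin{thm}[Symplectic version (cf.~Theorem \ref{iso} and Corollary
\ref{cor-symp})]\label{12}
Let $f:P\longrightarrow B$ be a smooth fiber bundle of closed connected
manifolds with connected fibers. Assume that $P$ has a closed $2$-form which is
symplectic on every fiber. If the real first Chern class of the vertical
tangent bundle is $f^*\lambda$ for some $\lambda\in H^2(B,\mathbb R)$, then
$\lambda$ is hyperbolic. In particular, $\lambda=0$ if $\pi_1(B)$ is amenable.
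\end{thm}

Several earlier ideas lie behind this theorem. For $B=S^2$ the vanishing of
$\lambda$ follows from Seidel's work on loops of Hamiltonian diffeomorphisms
\cite{seidel1}; see also \cite{seidel2}. For flat bundles one can average the
rotation numbers of Barge--Ghys \cite{bg} over the fiber (see
\cite{shelukhin}), but the bundles of algebraic geometry are not flat in
general. The use of Floer theory to obtain estimates which are linear in a
length goes back to Polterovich \cite{polterovich}. The shifting numbers of
Fan--Filip \cite{fanfilip} are a categorical relative of our estimate.

In the setting of \cite{ff}, Theorem \ref{11} takes the following form.

\begin{thm}[cf.~Theorem \ref{main2}]\label{13}
Let $(X,D)$ be a simple normal crossing pair with $D$ reduced, and let
$f:X\longrightarrow Y$ be a projective morphism onto a smooth projective
variety of dimension $d\geq 1$. Assume that all strata of $(X,D)$ are smooth
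over $Y$ and that $K_{X/Y}+D\sim_{\mathbb Q}f^*M$. Then $M$ is nef and $c_1(M)$
is hyperbolic. If $M$ is big, then $Y$ is weakly K\"ahler hyperbolic. If $M$ is
ample, then $Y$ is K\"ahler hyperbolic and
\[
(-1)^{d-p}\chi(Y,\Omega^p_Y)>0\qquad (0\leq p\leq d).
\]
\end{thm}

The nefness is not new. Some consequences of K\"ahler hyperbolicity are also
known for arbitrary variations of Hodge structure with sufficiently
nondegenerate period map. See \cite{bc} for the bigness of $K_Y$, and
\cite{eyssidieux}, \cite{aw}, \cite{dw} for signs of Euler characteristics. The
new point is that the class of the Hodge line bundle is itself hyperbolic.

It is not enough that each fiber be K\"ahler.

\begin{ex}
Let $f:X\longrightarrow \mathbb P^1$ be the twistor family of a K3 surface. The
fibers carry a smooth family of Ricci-flat K\"ahler forms, but
$f_*\omega_{X/\mathbb P^1}\simeq \mathcal O_{\mathbb P^1}(-2)$. So the curvature
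of the Hodge metric is not exact on the simply connected base. Thus Theorem
\ref{11} needs a closed form on the total space.
\end{ex}

Our results fall short of the natural goal, which is the same theorem for all
families of minimal models. In particular, we do not treat canonically polarized
fibers, where \cite{ff} has its main application. Remark \ref{rem-limit}
explains the obstacle. Unlike \cite{mcmullen}, we also do not construct a
complete metric of finite volume on a noncompact moduli space.

\begin{say}[Outline of the proof of Theorem \ref{11}]
The Ricci-flat metrics on the fibers define a symplectic parallel transport.
Along the boundary of a disc in $Y$, this transport is a Hamiltonian flow on a
fiber. Take any contractible closed orbit of the flow. The total rotation of the
linearized flow along the orbit is minus the Weil--Petersson area of the disc,
up to an error which is at most the length of the boundary. On the other hand,
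the fiber has $c_1=0$, so its Floer homology is $\mathbb Z$-graded. Since this
homology is nonzero in a fixed degree, some orbit has rotation bounded in terms
of the dimension. This gives (1) up to an additive constant, which disappears
when we apply the estimate to multiple covers of the disc. Then (2) follows
from (1) by duality.
\end{say}

\begin{say}[Why we do not use the period domain]\label{why}
Consider the period domain of Calabi--Yau threefolds with $h^{2,1}>0$. It
contains the projective space of lines in $H^{3,0}\oplus H^{1,2}$, and the Hodge
line bundle restricts to $\mathcal O(-1)$ there. So its curvature is not even
exact on the period domain. For simply connected threefolds with Euler number
$e\neq -48$ there is a way around this difficulty. The curvature formula for
the BCOV torsion (see \cite{fanglu}) identifies $(4+e/12)\,c_1(H^{3,0})$ with
the class $c_1(H^{3,0}\oplus H^{1,2})$, which comes from the Siegel space. I do
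not know such a relation in arbitrary dimension. Our proof of Theorem \ref{11}
uses the fibers themselves rather than their cohomology.
\end{say}

The paper is arranged as follows. Section \ref{sec2} defines the
Weil--Petersson form and the Teichm\"uller seminorm. Section \ref{sec3} contains
two lemmas on symplectic matrices and the result from Floer theory that we
need. In Section \ref{sec4} we introduce symplectic Calabi--Yau fibrations and
construct them from K\"ahler families. Section \ref{sec5} proves the
isoperimetric inequality, and Section \ref{sec6} turns it into a primitive. The
main theorems are proved in Section \ref{sec7}. Section \ref{sec8} gives
examples.

\begin{notation}
We write $\bD=\{z\in\mathbb C\mid |z|\leq 1\}$. For $u:\bD\longrightarrow B$,
the loop $s\mapsto u(e^{2\pi\ii s})$, $0\leq s\leq 1$, is denoted by
$\partial u$. If $N$ is a continuous seminorm on the tangent bundle of $B$ and
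$\gamma$ is a path, then $\int_\gamma N=\int N(\dot\gamma(s))\,ds$.

The \emph{trace norm} $\|S\|_1$ of a complex square matrix is the sum of its
singular values. It satisfies $|\tr(SZ)|\leq \|S\|_1$ whenever $Z$ has operator
norm at most one. An antilinear endomorphism of a Hermitian vector space has
the form $\xi\mapsto S\overline\xi$ in a unitary basis. We define its trace norm
to be $\|S\|_1$, which does not depend on the basis.
\end{notation}

\section{Preliminaries}\label{sec2}

We use the term Calabi--Yau in a wide sense, which includes tori,
hyperk\"ahler manifolds and their free quotients.

\begin{defn}[K\"ahler families of Calabi--Yau manifolds]\label{def-family}
Let $f:X\longrightarrow Y$ be a proper holomorphic submersion with connected
fibers $X_y$ of dimension $n\geq 1$. We call $f$ a \emph{K\"ahler family of
Calabi--Yau manifolds} if we are given
\begin{itemize}
\item a closed real $(1,1)$-form $\Theta_0$ on $X$ which is positive on every
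fiber, and
\item an isomorphism $\omega_{X/Y}^{\otimes m}\simeq f^*L$, where $m\geq 1$ and
$L$ is a line bundle on $Y$.
\end{itemize}
If $X$ is quasi-projective, then $\Theta_0$ can be taken to be the restriction
of a Fubini--Study form.
\end{defn}

\begin{say}[The Weil--Petersson form]\label{say-wp}
Let $t=(t^j)$ be local coordinates on $Y$ and let $(t,z^1,\ldots,z^n)$ be local
coordinates on $X$. A local generator $\sigma$ of $L$ can be written as
$\varphi(t,z)(dz^1\wedge\cdots\wedge dz^n)^{\otimes m}$, where $\varphi$ is
holomorphic and has no zeros. It defines volume forms
\[
\mu_\sigma=|\varphi|^{2/m}\prod_{\alpha}\ii\, dz^\alpha\wedge d\overline z^\alpha
\]
on the fibers. We put
\[
c_\sigma(y)=\int_{X_y}\mu_\sigma,\qquad
\WP=-\ii\,\partial\overline\partial\log c_\sigma .
\]
The form $\WP$ is independent of $\sigma$ and represents
$\frac{2\pi}{m}c_1(L)$. It is semipositive, and its null space at $y$ is the
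kernel of the Kodaira--Spencer map (see \cite{grif}, \cite{tian}). The case
$m>1$ of this fact reduces, locally on $Y$, to the case $m=1$ by the \'etale
cover on which $\sigma$ has an $m$-th root. We will use it only in Section
\ref{sec7}.
\end{say}

\begin{say}[Ricci-flat metrics on the fibers]\label{say-rf}
The volume $\nu=\int_{X_y}\Theta_0^n$ is locally constant because $\Theta_0$ is
closed. By Yau's theorem \cite{yau}, each fiber has a unique K\"ahler potential
$\rho_y$ with
\[
(\Theta_0|_{X_y}+\ii\,\partial\overline\partial\rho_y)^n
=\frac{\nu\,\mu_\sigma}{c_\sigma(y)},\qquad \int_{X_y}\rho_y\,\Theta_0^n=0.
\]
The linearization of this equation is a Laplace operator. So, by the implicit
function theorem, the $\rho_y$ form a smooth function $\rho$ on $X$. We put
$\Theta=\Theta_0+\ii\,\partial\overline\partial\rho$ and write its restriction
to the fibers as
$\ii\sum g_{\alpha\overline\beta}\,dz^\alpha\wedge d\overline z^\beta$. Then
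$\det g$ is a constant multiple of $|\varphi|^{2/m}/c_\sigma$. Hence
\begin{equation}\label{eq-ricci}
\ii\,\partial\overline\partial\log\det g=f^*\WP
\end{equation}
on the total space $X$.
\end{say}

The next construction is Schumacher's horizontal lift (see \cite{schumacher}).

\begin{defn}[Teichm\"uller seminorm]\label{def-norm}
Let $v=w+\overline w$ be a real tangent vector at $y\in Y$, with $w$ of type
$(1,0)$. Along $X_y$ there is a unique lift
\[
W=w+\sum_\alpha a^\alpha\frac{\partial}{\partial z^\alpha}
\]
of $w$ which is $\Theta$-orthogonal to the fiber. It has type $(1,0)$ because
$\Theta$ has type $(1,1)$. The tensor
$A_v=(\partial a^\alpha/\partial\overline z^\beta)$ represents the
Kodaira--Spencer class of $w$. We regard it as an antilinear endomorphism of the
tangent bundle of $X_y$ and put
\[
\|v\|_T=\max_{x\in X_y}\|A_v(x)\|_1 .
\]
\end{defn}

For $n=1$, this is the supremum norm of a Beltrami differential, that is, the
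classical Teichm\"uller norm.

\section{Generalities on paths of symplectic matrices}\label{sec3}

\begin{say}\label{say-rot}
We give $\mathbb R^{2n}=\mathbb C^n$ its standard symplectic form. An element
$M$ of $\Sp=\Sp(2n,\mathbb R)$ can be written uniquely as
\[
M\xi=U_M\xi+Q_M\overline\xi
\]
with complex matrices $U_M$ and $Q_M$. Evaluating the symplectic form on $M\xi$
and $M(\ii\,\xi)$, we get
\[
|U_M\xi|^2-|\overline{Q}_M\xi|^2=|\xi|^2 .
\]
So $U_M$ is invertible and $\overline Q_MU_M^{-1}$ has operator norm less than
one. For a path $\Psi:[0,1]\longrightarrow \Sp$, let $\rot(\Psi)$ be the total
change of a continuous argument of $\det U_{\Psi(s)}$. It is additive under
concatenation and invariant under homotopies with fixed end points.
\end{say}

\begin{lem}\label{lem-ode}
Let $\Psi$ be a smooth path in $\Sp$. Assume that every curve
$\xi(s)=\Psi(s)\xi_0$ satisfies
\[
\dot\xi=K(s)\xi+S(s)\overline\xi
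\]
for some complex matrices $K(s)$ and $S(s)$. Then
\[
\Bigl|\rot(\Psi)-\int_0^1\im\tr K(s)\,ds\Bigr|\leq\int_0^1\|S(s)\|_1\,ds .
\]
\end{lem}

\begin{proof}
Write $U=U_{\Psi(s)}$ and $Q=Q_{\Psi(s)}$. The complex linear part of the
equation is $\dot U=KU+S\overline Q$. Therefore
\[
\frac{d}{ds}\log\det U=\tr K+\tr(S\overline QU^{-1}).
\]
By \ref{say-rot}, the last term has absolute value at most $\|S\|_1$. We take
imaginary parts and integrate.
\end{proof}

\begin{say}[Conley--Zehnder index]\label{say-cz}
We put $\Sp^*=\{M\in\Sp\mid\det(M-1)\neq 0\}$. A path $\Psi$ is
\emph{nondegenerate} if $\Psi(0)=1$ and $\Psi(1)\in\Sp^*$. Such a path has an
integer index $\mu(\Psi)$. We need the following two facts (see \cite{cz} and
\cite[Section 3]{sz}).
\begin{itemize}
\item[(i)] Every loop in $\Sp^*$ is contractible in $\Sp$.
\item[(ii)] Two nondegenerate paths with the same index are homotopic through
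nondegenerate paths.
\end{itemize}
\end{say}

The next lemma is well known in terms of the mean index. We prove it in the
form we use.

\begin{lem}\label{lem-bound}
For all $n$ and $k$, there is a constant $C(n,k)$ such that
$|\rot(\Psi)|\leq C(n,k)$ for every nondegenerate path $\Psi$ with
$\mu(\Psi)=k$.
\end{lem}

\begin{proof}
By \ref{say-cz} (i), the function $\det U_M$ has a continuous argument
$\vartheta$ on $\Sp^*$. We cover $\Sp^*$ by the four subsets defined by
$\pm\re\det U_M>0$ and $\pm\im\det U_M>0$. They are semialgebraic, so each has
finitely many connected components. On each component, $\vartheta$ takes values
in an interval of length $\pi$. Hence $\vartheta$ is bounded.

Fix a nondegenerate path $\Psi_k$ of index $k$. By \ref{say-cz} (ii), the path
$\Psi$ is homotopic with fixed end points to $\Psi_k$ followed by a path in
$\Sp^*$. Thus
\[
\rot(\Psi)=\rot(\Psi_k)+\vartheta(\Psi(1))-\vartheta(\Psi_k(1)),
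\]
which is bounded independently of $\Psi$.
\end{proof}

\begin{say}\label{say-orbit}
Let $(F,\Theta_F)$ be a closed connected symplectic manifold of dimension $2n$
whose first Chern class vanishes on $\pi_2(F)$. A smooth function $H$ on
$\mathbb R/\mathbb Z\times F$ defines vector fields $Z_s$ by
$\iota_{Z_s}\Theta_F=dH_s$. Let $x$ be a contractible $1$-periodic orbit of
$Z_s$. Choose a smooth map $h:\bD\longrightarrow F$ with $\partial h=x$ and a
symplectic trivialization of $h^*TF$. The linearized flow along $x$ then becomes
a path $\Psi$ in $\Sp$ starting at $1$. If $\Psi$ is nondegenerate, we call $x$
nondegenerate and put $\mu(x)=\mu(\Psi)$. This integer does not depend on the
trivialization. It does not depend on $h$ because $c_1$ vanishes on $\pi_2(F)$.
\end{say}

We need only one result from Floer theory.

\begin{thm}[{Hofer--Salamon \cite[Theorem 6.1]{hs}}]\label{thm-hs}
In the situation of {\rm \ref{say-orbit}}, there is a $C^\infty$-dense set of
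functions $H$ with the following properties. All contractible $1$-periodic
orbits are nondegenerate. Over a Novikov ring $\Lambda$, they generate a complex
graded by $\mu$ whose $k$-th homology is
$H_{k+n}(F,\mathbb Z/2)\otimes\Lambda$. In particular, there is such an orbit
$x$ with $\mu(x)=n$.
\end{thm}

Both $H_0(F,\mathbb Z/2)$ and $H_{2n}(F,\mathbb Z/2)$ are nonzero, so the last
assertion holds for either sign convention for $\mu$.

\section{Symplectic Calabi--Yau fibrations of geometric origin}\label{sec4}

In this section, we isolate the structure used in the proof. Then we show that
a K\"ahler family of Calabi--Yau manifolds has this structure (Theorem
\ref{thm-origin}).

\begin{defn}[Symplectic Calabi--Yau fibrations]\label{def-scy}
A \emph{symplectic Calabi--Yau fibration} over a smooth manifold $B$, possibly
with boundary, consists of
\begin{itemize}
\item a smooth fiber bundle $f:P\longrightarrow B$ with closed connected fibers
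of dimension $2n$, whose vertical tangent bundle we denote by $V$,
\item a closed $2$-form $\Theta$ on $P$ which is nondegenerate on $V$,
\item a complex structure $J$ on $V$ which is compatible with $\Theta$, so that
$V$ is a Hermitian vector bundle, and
\item a closed real $2$-form $\eta$ on $B$, together with a unitary connection
$\nabla^0$ on the complex line bundle $\det V$ whose curvature is
$\ii\,f^*\eta$.
\end{itemize}
Since $\nabla^0$ is flat on the fibers, their first Chern class vanishes on
$\pi_2$.
\end{defn}

\begin{say}[The associated seminorm]\label{say-N}
A vector field $v$ on $B$ has a unique \emph{horizontal lift} $v^h$, that is, a
lift which is $\Theta$-orthogonal to $V$. The Lie derivative
$L_{v^h}\Theta=d\iota_{v^h}\Theta$ restricts to zero on the fibers. So parallel
transport along paths in $B$ is symplectic.

For a section $\xi$ of $V$, we put $\mathcal L_v\xi=[v^h,\xi]$. In local product
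coordinates, with fiber coordinates $x$ and $v^h=v+a_v$, we have
\begin{equation}\label{eq-lie}
\mathcal L_v\xi=v^h(\xi)-\frac{\partial a_v}{\partial x}\,\xi .
\end{equation}
Thus $\mathcal L$ is a covariant derivative along horizontal curves. It
preserves $\Theta|_V$, and its parallel sections are given by the derivative of
parallel transport. We put
\[
\nabla_v=\tfrac12(\mathcal L_v+J^{-1}\mathcal L_vJ),\qquad
A_v=\nabla_v-\mathcal L_v .
\]
Then $\nabla_v$ preserves $\Theta|_V$ and commutes with $J$, so it is unitary.
The difference $A_v$ is an antilinear endomorphism of $V$. On $\det V$ we have
\[
\det\nabla_v=\nabla^0_{v^h}+\ii\,b_v
\]
for a real function $b_v$. On the fiber over $y\in B$, both $A_v$ and $b_v$
depend only on $v(y)$, and they depend on it linearly. Hence
\[
N(v)=\max_{x\in f^{-1}(y)}\bigl(\|A_v(x)\|_1+|b_v(x)|\bigr),
\qquad v\in T_yB,
\]
is a continuous seminorm on $TB$.

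All the data can be pulled back by a smooth map $u:B'\longrightarrow B$. By
\eqref{eq-lie}, the pulled-back fibration has the form $u^*\eta$ and the
seminorm $N\circ du$.
\end{say}

The following lemma is standard.

\begin{lem}\label{lem-ham}
Assume that $B=\bD$. Put $F=f^{-1}(0)$ and $\Theta_F=\Theta|_F$. Then there is a
trivialization $P\simeq\bD\times F$ in which $\Theta$ restricts to $\Theta_F$
on every fiber and
\[
\Theta|_{\partial\bD\times F}=\Theta_F+dH\wedge ds
\]
for a smooth function $H$. Here $s\in\mathbb R/\mathbb Z$ is the coordinate on
$\partial\bD$. The horizontal lift of $\partial/\partial s$ is
$\partial/\partial s+Z_s$, where $\iota_{Z_s}\Theta_F=dH_s$.
\end{lem}

\begin{proof}
We trivialize $P$ by parallel transport along the segments $r\mapsto rz$. Then
$\Theta$ restricts to $\Theta_F$ on every fiber, and the radial vector field $E$
on $\bD\times F$ is horizontal. Put $m_r(z,x)=(rz,x)$. The homotopy formula
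gives
\[
\Theta-\Theta_F=d\beta,\qquad \beta=\int_0^1m_r^*(\iota_E\Theta)\,\frac{dr}{r}.
\]
Since $E$ is horizontal, $\beta$ vanishes on vertical vectors. So its restriction
to $\partial\bD\times F$ has the form $H\,ds$. Finally, for a vertical vector $Z$,
the contraction of $\Theta_F+dH\wedge ds$ with $\partial/\partial s+Z$ restricts
to $\iota_Z\Theta_F-dH_s$ on a fiber. This proves the last assertion.
\end{proof}

\begin{thm}\label{thm-origin}
Let $f:X\longrightarrow Y$ be a K\"ahler family of Calabi--Yau manifolds. Let
$\Theta$ be as in {\rm \ref{say-rf}}, let $J$ be the complex structure of the
fibers, and let $\nabla^0$ be the Chern connection of $\det T_{X/Y}$. These data
form a symplectic Calabi--Yau fibration with
\[
\eta=\WP\quad\text{and}\quad N=\|\cdot\|_T .
\]
\end{thm}

\begin{proof}
Put $e=\partial/\partial z^1\wedge\cdots\wedge\partial/\partial z^n$. Then
$\nabla^0e=\partial\log\det g\otimes e$. By \eqref{eq-ricci}, the curvature of
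$\nabla^0$ is $\overline\partial\partial\log\det g=\ii\,f^*\WP$.

Let $w$ be a vector field of type $(1,0)$ with constant coefficients in the
coordinates $t$. Let $v$, $W$ and $a^\alpha$ be as in Definition \ref{def-norm},
so that $v^h=W+\overline W$. If a vertical vector field $\xi$ has complex
components $\xi^\alpha$, then \eqref{eq-lie} reads
\[
(\mathcal L_v\xi)^\alpha=v^h(\xi^\alpha)
-\sum_\beta\frac{\partial a^\alpha}{\partial z^\beta}\,\xi^\beta
-\sum_\beta\frac{\partial a^\alpha}{\partial\overline z^\beta}\,
\overline{\xi^\beta}.
\]
The first two terms form $\nabla_v\xi$. So the tensor $A_v$ of \ref{say-N} is
the tensor of Definition \ref{def-norm}, and
\[
(\det\nabla_v)e=-\Bigl(\sum_\alpha\frac{\partial a^\alpha}{\partial z^\alpha}
\Bigr)e,\qquad \nabla^0_{v^h}e=W(\log\det g)\,e .
\]
The form $L_W\Theta=d\iota_W\Theta$ restricts to zero on the fibers, and hence so
does $L_W\Theta^n$. Since $L_Wdt^j=L_Wd\overline t^j=0$, this means that
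\[
W(\det g)+\det g\,\sum_\alpha\frac{\partial a^\alpha}{\partial z^\alpha}=0 .
\]
Therefore $b_v=0$ and $N(v)=\|v\|_T$.
\end{proof}

\section{Isoperimetric theorem}\label{sec5}

This section is purely symplectic.

\begin{thm}[Isoperimetric theorem]\label{iso}
Consider a symplectic Calabi--Yau fibration over $B$. For every smooth map
$u:\bD\longrightarrow B$, we have
\[
\Bigl|\int_{\bD}u^*\eta\Bigr|\leq\int_{\partial u}N .
\]
\end{thm}

\begin{proof}
In Steps \ref{st1} and \ref{st2}, we assume that $B=\bD$ and use the
trivialization of Lemma \ref{lem-ham}. We write $\gamma$ for the boundary loop.

\begin{step}\label{st1}
Let $x$ be a contractible $1$-periodic orbit of $Z_s$, and choose
$h:\bD\longrightarrow F$ with $\partial h=x$. Then $\psi(z)=(z,h(z))$ is a
section of $f$ whose boundary $\partial\psi$ is a horizontal curve. Choose a
unitary frame $e_1,\ldots,e_n$ of $\psi^*V$ over $\bD$. Since $\psi^*V=h^*TF$ as
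symplectic vector bundles, this frame is a trivialization as in
\ref{say-orbit}. Let $\Psi$ be the resulting path. We claim that
\begin{equation}\label{eq-key}
\Bigl|\rot(\Psi)+\int_{\bD}\eta\Bigr|\leq\int_\gamma N .
\end{equation}

In our frame, along $\partial\psi$, we can write
\[
\nabla_{\dot\gamma}=\frac{d}{ds}+\Gamma(s),\qquad
A_{\dot\gamma}\xi=S(s)\overline\xi .
\]
The linearized flow is defined by $\mathcal L_{\dot\gamma}\xi=0$, that is, by
$\dot\xi=-\Gamma\xi+S\overline\xi$. So Lemma \ref{lem-ode} gives
\[
\Bigl|\rot(\Psi)+\int_0^1\im\tr\Gamma\,ds\Bigr|\leq\int_0^1\|S\|_1\,ds .
\]
Let $\ii\,\alpha$ be the connection form of $\psi^*\nabla^0$ in the frame
$e_1\wedge\cdots\wedge e_n$. Then $\alpha$ is a real $1$-form on $\bD$, and
\begin{equation}\label{eq-section}
d\alpha=\psi^*f^*\eta=\eta .
\end{equation}
By the definition of $b$, we have
$\im\tr\Gamma=\alpha(\dot\gamma)+b_{\dot\gamma}$ along $\partial\psi$. Stokes's
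theorem now gives
\[
\Bigl|\rot(\Psi)+\int_{\bD}\eta\Bigr|
\leq\int_0^1\bigl(\|S\|_1+|b_{\dot\gamma}|\bigr)\,ds .
\]
The integrand is at most $N(\dot\gamma)$. This proves \eqref{eq-key}.
\end{step}

\begin{step}\label{st2}
We prove
\begin{equation}\label{eq-const}
\Bigl|\int_{\bD}\eta\Bigr|\leq\int_\gamma N+C(n,n),
\end{equation}
where $C(n,n)$ is the constant of Lemma \ref{lem-bound}.

By Theorem \ref{thm-hs}, there are functions $G_j$ on
$\mathbb R/\mathbb Z\times F$, tending to zero in the $C^\infty$-topology, such
that $H+G_j$ has a nondegenerate contractible orbit of index $n$. Let $\chi$ be
a radial function on $\bD$ which is $0$ near the center and $1$ near the
boundary. We extend $s$ to $\bD\setminus\{0\}$ as the angular coordinate and put
\[
\Theta_j=\Theta+d(\chi\,G_j\,ds).
\]
This form is closed and agrees with $\Theta$ on $V$. So it defines a symplectic
Calabi--Yau fibration with the same $J$, $\nabla^0$ and $\eta$. Its parallel
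transport along $\gamma$ is the Hamiltonian flow of $H+G_j$. Let $N_j$ be its
seminorm. We apply Step \ref{st1} to the orbit of index $n$ and use Lemma
\ref{lem-bound}. This gives
\[
\Bigl|\int_{\bD}\eta\Bigr|\leq\int_\gamma N_j+C(n,n).
\]
The horizontal lifts of $\dot\gamma$ for $\Theta_j$ converge to that for
$\Theta$ in the $C^\infty$-topology. By \eqref{eq-lie}, $N_j(\dot\gamma)$
converges uniformly to $N(\dot\gamma)$. Thus we obtain \eqref{eq-const}.
\end{step}

\begin{step}
Now let $B$ and $u$ be arbitrary. For a positive integer $k$, put
$u_k(z)=u(z^k)$. We apply \eqref{eq-const} to the pull-back of the fibration by
$u_k$ and get
\[
k\Bigl|\int_{\bD}u^*\eta\Bigr|\leq k\int_{\partial u}N+C(n,n).
\]
The constant does not depend on $k$.
\end{step}

We divide by $k$ and let $k$ tend to infinity.
\end{proof}

By averaging, we obtain an inequality of Arakelov type for maps which need not
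be holomorphic. Example \ref{ex-faltings} relates it to the classical one.

\begin{cor}\label{cor-closed}
Let $C$ be a closed oriented surface with a metric of constant curvature
$-\kappa^2$, where $\kappa\in\{0,1\}$, and with area form $dS$. Let
$u:C\longrightarrow B$ be a smooth map. For $p\in C$, let $\overline N(p)$ be
the mean of $N\circ du$ on the unit circle of $T_pC$. Then
\[
\Bigl|\int_Cu^*\eta\Bigr|\leq\kappa\int_C\overline N\,dS .
\]
\end{cor}

\begin{proof}
Let $a(r)$ and $l(r)$ be the area and the circumference of a disc of radius $r$
in the universal cover of $C$. For each $p\in C$, we apply Theorem \ref{iso} to
the disc of radius $r$ around a lift of $p$. Then we integrate over $p$.

The unit tangent vectors of the boundary circle are obtained from the unit
vectors at $p$ by the geodesic flow for time $r$, followed by a rotation through
a right angle. Both operations preserve the Liouville measure on the unit tangent
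bundle. Hence the boundary terms integrate to $l(r)\int_C\overline N\,dS$. The
same argument, applied to the circles of radius at most $r$, shows that the
integrals of $u^*\eta$ over the discs integrate to $a(r)\int_Cu^*\eta$. So
\[
a(r)\Bigl|\int_Cu^*\eta\Bigr|\leq l(r)\int_C\overline N\,dS .
\]
Finally, $l(r)/a(r)$ tends to $\kappa$ as $r$ tends to infinity.
\end{proof}

\section{Primitives with prescribed bounds}\label{sec6}

The passage from an isoperimetric inequality to a bounded primitive is a known
principle (see \cite{sikorav}). To keep the sharp constant, we use the action
potential as in \cite{cipp}.

\begin{lem}\label{lem-prim}
Let $B$ be a simply connected manifold without boundary, $\eta$ a closed
$2$-form on $B$, and $N$ a continuous seminorm on $TB$. Assume that
$|\int_{\bD}u^*\eta|\leq\int_{\partial u}N$ for every smooth map
$u:\bD\longrightarrow B$. Then, for every Riemannian norm $|\cdot|$ on $B$, there
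is a smooth $1$-form $\theta$ with $d\theta=\eta$ and
$|\theta(v)|\leq N(v)+|v|$ for all $v$.
\end{lem}

\begin{proof}
Taking discs with constant boundary, we see that $\eta$ vanishes on $\pi_2(B)$.
By the theorems of Hurewicz and de Rham, $\eta=d\alpha$ for a smooth $1$-form
$\alpha$. A piecewise smooth loop $\gamma$ can be reparametrized as a smooth
loop, which bounds a smooth disc. Hence
\begin{equation}\label{eq-loop}
\Bigl|\int_\gamma\alpha\Bigr|\leq\int_\gamma N .
\end{equation}

Fix $y_0\in B$ and put
\[
\phi(y)=\sup_\gamma\Bigl(\int_\gamma\alpha-\int_\gamma N\Bigr),
\]
where $\gamma$ runs over the piecewise smooth paths from $y_0$ to $y$. If we
close each $\gamma$ by one fixed path from $y$ to $y_0$, then \eqref{eq-loop}
shows that $\phi(y)$ is finite. Let $c$ be a path from $y$ to $y'$.
Concatenating with $c$ and with its inverse, we obtain
\[
\Bigl|\phi(y')-\phi(y)-\int_c\alpha\Bigr|\leq\int_cN .
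\]
So $\phi$ is locally Lipschitz. At every point where it is differentiable, and
hence almost everywhere, we have $|(d\phi-\alpha)(v)|\leq N(v)$ for all $v$.

It remains to smooth $\phi$. Let $(\chi_i)_{i\geq 1}$ be a locally finite
partition of unity such that each $\chi_i$ has compact support in a chart. Let
$\phi_i$ be the convolution of $\phi$ with a mollifier in that chart. Since
$\alpha$ and $N$ are continuous, we can choose the mollifier so concentrated that
\[
|(d\phi_i-\alpha)(v)|\leq N(v)+\tfrac12|v|,\qquad
|\phi_i-\phi|\,|d\chi_i|\leq 2^{-i-1}
\]
on the support of $\chi_i$. We put $\theta=\alpha-d\bigl(\sum_i\chi_i\phi_i\bigr)$.
Since $\sum_id\chi_i=0$, we have
\[
\theta=\sum_i\chi_i(\alpha-d\phi_i)-\sum_i(\phi_i-\phi)\,d\chi_i .
\]
This gives the required bound.
\end{proof}

\begin{cor}[Theorem \ref{12}]\label{cor-symp}
Under the assumptions of Theorem {\rm \ref{12}}, the class $\lambda$ is
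hyperbolic. It is zero if $\pi_1(B)$ is amenable.
\end{cor}

\begin{proof}
Choose a compatible complex structure on the vertical tangent bundle $V$ and a
closed form $\eta$ in the class $-2\pi\lambda$. Then $-f^*\eta/2\pi$ represents
$c_1(V)$. So $\det V$ has a unitary connection with curvature $\ii\,f^*\eta$, and
we have a symplectic Calabi--Yau fibration. We apply Theorem \ref{iso} and Lemma
\ref{lem-prim} on the universal cover of $B$, with a metric lifted from $B$.
Since $B$ is compact, $N$ is bounded by a multiple of this metric. Hence
$\lambda$ is hyperbolic. The last assertion holds because a finite complex with
amenable fundamental group has no nonzero hyperbolic class
(\cite[Theorem 3.2]{bk}).
\end{proof}

\section{Hodge line bundles}\label{sec7}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $f:X\longrightarrow Y$ be a K\"ahler family of Calabi--Yau manifolds over a
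connected complex manifold, with $\omega_{X/Y}^{\otimes m}\simeq f^*L$. Then
{\rm (1)} and {\rm (2)} of Theorem {\rm \ref{11}} hold. If $Y$ is compact, then
$c_1(L)$ is hyperbolic.
\end{thm}

\begin{proof}
Assertion (1) follows from Theorems \ref{thm-origin} and \ref{iso}. It applies
in particular to the image of any disc in $\widetilde Y$. So (2) follows from
Lemma \ref{lem-prim}. If $Y$ is compact, then $\|\cdot\|_T$ is bounded by a
multiple of any Riemannian norm on $Y$. Hence (2) shows that
$[\WP]=\frac{2\pi}{m}c_1(L)$ is hyperbolic.
\end{proof}

\begin{say}[Consequences of hyperbolicity]\label{say-known}
Let $Y$ be a compact K\"ahler manifold of dimension $d\geq 1$. We quote two
results.
\begin{itemize}
\item[(a)] If $Y$ is K\"ahler hyperbolic, then
$(-1)^{d-p}\chi(Y,\Omega_Y^p)>0$ for $0\leq p\leq d$
(\cite[Theorem 0.4.A]{gromov}). In particular, the topological Euler number of
$Y$ is nonzero and has sign $(-1)^d$.
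\item[(b)] If $Y$ is weakly K\"ahler hyperbolic, then $Y$ is of general type and
$\pi_1(Y)$ is not amenable (\cite{bdet}).
\end{itemize}
\end{say}

For simple normal crossing pairs and their strata, we follow
\cite[Section 2]{ff}.

\begin{thm}\label{main2}
Let $(X,D)$ be a simple normal crossing pair with $D$ reduced, and let
$f:X\longrightarrow Y$ be a projective morphism onto a smooth projective variety
of positive dimension. Assume that all strata of $(X,D)$ are smooth over $Y$ and
that $K_{X/Y}+D\sim_{\mathbb Q}f^*M$ for a $\mathbb Q$-divisor $M$ on $Y$.
\begin{enumerate}
\item $M$ is nef and $c_1(M)$ is hyperbolic.
\item If $M$ is big, then $Y$ is weakly K\"ahler hyperbolic.
\item If $M$ is ample, then $Y$ is K\"ahler hyperbolic, so the inequalities of
{\rm \ref{say-known} (a)} hold.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T$ be a stratum of $(X,D)$ which is minimal under inclusion, and let $X_i$
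be an irreducible component of $X$ containing it. We have
$(K_X+D)|_{X_i}=K_{X_i}+\Delta_i$, where $\Delta_i$ is a reduced simple normal
crossing divisor. The variety $T$ is $X_i$ or a component of an intersection of
components of $\Delta_i$. By minimality, every component of $\Delta_i$ which
meets $T$ contains $T$. So adjunction gives $(K_X+D)|_T\sim K_T$.

The morphism $T\longrightarrow Y$ is smooth and projective, and hence
surjective. Let
\[
T\overset{g}{\longrightarrow}Y'\overset{\tau}{\longrightarrow}Y
\]
be its Stein factorization. Then $\tau$ is finite and \'etale, $g$ is smooth with
connected fibers, and $K_{T/Y'}\sim_{\mathbb Q}g^*\tau^*M$. If $g$ is an
isomorphism, then $\tau^*M\sim_{\mathbb Q}0$ and (1) is clear. Otherwise $g$ is a
K\"ahler family of Calabi--Yau manifolds with
$L=\mathcal O_{Y'}(m\tau^*M)$ for a sufficiently divisible $m$. By \ref{say-wp}
and Theorem \ref{main}, $\tau^*M$ is nef and its class is hyperbolic. Since $Y$
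and $Y'$ have the same universal cover, we obtain (1). Assertions (2) and (3)
follow from (1) and the definitions.
\end{proof}

We state separately the case of smooth families. The second hypothesis below
holds when the map from $Y$ to the moduli stack of numerically polarized
Calabi--Yau manifolds has finite fibers.

\begin{cor}
Let $f:X\longrightarrow Y$ be a smooth morphism with connected fibers between
smooth projective varieties, with $\dim X>\dim Y>0$. Assume that
$K_{X/Y}\sim_{\mathbb Q}f^*M$.
\begin{enumerate}
\item If the Kodaira--Spencer map is injective at some point, then $Y$ is weakly
K\"ahler hyperbolic.
\item If, for every irreducible subvariety $Z\subset Y$, the Kodaira--Spencer map
is injective on $T_zZ$ for some smooth point $z$ of $Z$, then $Y$ is K\"ahler
hyperbolic.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Z\subset Y$ be irreducible of dimension $k>0$. If the Kodaira--Spencer map
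is injective on $T_zZ$ at a smooth point, then \ref{say-wp} gives
\[
M^k\cdot Z=\int_Z\Bigl(\frac{\WP}{2\pi}\Bigr)^k>0 .
\]
So the nef divisor $M$ is big in case (1). It is ample in case (2) by the
Nakai--Moishezon criterion. We apply Theorem \ref{main2}.
\end{proof}

\begin{rem}\label{rem-limit}
Suppose that the fibers are canonically polarized and carry their
K\"ahler--Einstein metrics. The computation of $b_v=0$ in Theorem
\ref{thm-origin} is unchanged. However, the curvature of $\omega_{X/Y}$ is no
longer pulled back from $Y$, so \eqref{eq-section} fails. The argument can then
only concern the integral of this curvature over one section which we do not
control, whereas the Weil--Petersson form is an average over the whole fiber. I
do not know whether the Weil--Petersson class is hyperbolic in this case when the
fibers have dimension at least two.
\end{rem}

\section{Examples}\label{sec8}

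We end with three examples. They concern the constant in Theorem \ref{11}, its
relation to the Arakelov inequality, and the smoothness assumption.

\begin{ex}[Sharpness]\label{ex-sharp}
Let $Y$ be the upper half plane with coordinate $\tau=x+\ii\,y$, and let
$E_\tau=\mathbb C/(\mathbb Z+\tau\mathbb Z)$. We write $z=p+\tau q$ with $p$ and
$q$ real. The form
\[
\Theta=dp\wedge dq=\frac{\ii}{2y}\,(dz-q\,d\tau)\wedge
(d\overline z-q\,d\overline\tau)
\]
is closed, has type $(1,1)$, and is flat on the fibers. The horizontal lift of
$\partial/\partial\tau$ is $\partial/\partial\tau+q\,\partial/\partial z$, where
$q=(z-\overline z)/(2\ii\,y)$. Therefore
\[
\|\cdot\|_T=\frac{|d\tau|}{2y},\qquad
\WP=-\ii\,\partial\overline\partial\log y=\frac{dx\wedge dy}{2y^2}.
\]
For the family $E_\tau^n$, both are multiplied by $n$. For a hyperbolic disc of
radius $r$, Theorem \ref{11} (1) becomes
\[
n\pi(\cosh r-1)\leq n\pi\sinh r .
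\]
The ratio of the two sides tends to one as $r$ tends to infinity. So the constant
cannot be improved for any $n$.
\end{ex}

\begin{ex}[Arakelov inequality]\label{ex-faltings}
Let $f:X\longrightarrow C$ be a smooth family of principally polarized abelian
varieties of dimension $n$ over a compact curve of genus $g\geq 2$. Put
$\delta=\deg f_*\omega_{X/C}$. Locally, let $\tau$ be the period matrix and put
$R=\im\tau$. We use the form $\sum_j dp_j\wedge dq_j$, as in Example
\ref{ex-sharp}. For a unit vector $v=w+\overline w$ of the hyperbolic metric on
$C$, we find in a unitary frame that
\[
A_v=\frac{\ii}{2}\,R^{-1/2}\,w(\tau)\,R^{-1/2},\qquad
\WP=2\tr(A_vA_v^*)\,dS .
\]
Since $\|A_v\|_1^2\leq n\tr(A_vA_v^*)$, we have
$\int_C\overline N^2dS\leq n\pi\delta$. Corollary \ref{cor-closed} and the
Cauchy--Schwarz inequality give
\[
(2\pi\delta)^2\leq 4\pi(g-1)\cdot n\pi\delta .
\]
Thus $\delta\leq n(g-1)$. This is the Arakelov inequality for smooth families of
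abelian varieties (cf.~\cite{faltings}) with its sharp constant.
\end{ex}

\begin{ex}[Singular fibers]
Let $f:X\longrightarrow\mathbb P^1$ be the rational elliptic surface given by a
general pencil of plane cubics. Its local monodromies are unipotent, and
$f_*\omega_{X/\mathbb P^1}\simeq\mathcal O_{\mathbb P^1}(1)$. This sheaf is
semipositive, as \cite[Theorem 1.1]{ff} predicts, but its class is not
hyperbolic. So, unlike semipositivity, hyperbolicity does not pass to the
canonical extension, and the strata in Theorem \ref{main2} must be smooth over
all of $Y$.
\end{ex}

\end{document}
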